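\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\X}{\mathfrak X}
\newcommand{\cL}{\mathcal L}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title{Rigid closed Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed Poisson manifolds without moduli: every nearby Poisson structure is isomorphic to the given one, and the Poisson cohomology vanishes above degree one. They exist in every dimension greater than two and in every positive even rank, but not on surfaces. We describe their symplectic groupoids and show that their deformation quantization is unique.
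\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Poisson manifold $(M,\pi)$ has two global counterparts. One is its integration. This is a symplectic groupoid when the obstructions of \cite{CF04} vanish, and in general it is the relational symplectic groupoid that Cattaneo and Contreras \cite{CC} extract from the Poisson sigma model \cite{CFe}. The other is its deformation quantization \cite{Kon}, to which the integration is meant to lead. Both come in families, governed by the same space $H^2_\pi(M)$. Its classes are the first order deformations of $\pi$, and they also parametrize the choices that remain at each order in the construction of a star product.

It is natural to ask whether these parameters can be absent. Locally they can. Conn's theorem \cite{Conn} is a rigidity statement near a zero of $\pi$. It was explained in terms of groupoids with compact source fibers by Crainic and Fernandes \cite{CF11}, and extended to neighborhoods of Poisson submanifolds by M\u{a}rcu\c{t} \cite{Mar}. A case with noncompact fibers is treated in \cite{MZ}.

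On a closed manifold there is a difficulty. A rigid $\pi$ is isomorphic to its multiples $c\pi$ for $c$ near $1$, so it cannot have a finite nonzero invariant that changes under scaling. This excludes symplectic and log symplectic structures. Compactness of the groupoid does not help, since Poisson manifolds of compact type have $H^2_\pi(M)\neq0$ \cite{PMCT}. The deformation theory developed in \cite{Mar,PMCT,CFM} thus leaves a basic question: can a closed Poisson manifold of dimension greater than one be rigid, or even have $H^2_\pi(M)=0$? We know of no example in the literature.

We answer this question in every dimension (Theorem \ref{main}). Closed rigid Poisson manifolds exist in all dimensions except two, and every positive even rank occurs. In our examples the whole Poisson cohomology is spanned by the constants and the modular class. One example lives on a homology sphere.

The proof has two parts. First, we replace compactness by hyperbolicity. Our symplectic leaves are the weak stable leaves of an Anosov flow that rescales $\pi$, and we contract the Poisson complex by explicit operators. The small divisors that appear are controlled by algebraic number theory in one family of examples and by a spectral gap in the other. Second, a Nash--Moser iteration turns the contraction into rigidity. It applies to all nearby Poisson structures, with no assumption on their rank.

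The ingredients have a history. The bivectors come from the Jordanian solutions of the classical Yang--Baxter equation and their extensions \cite{KLM}. The iteration follows the pattern of \cite{Conn,Ham,Mar}. The closest earlier results concern the underlying foliations. Their smooth stability was proved by Ghys and Sergiescu for hyperbolic torus bundles in dimension three \cite{GS}, and by El Kacimi Alaoui and Nicolau for certain higher dimensional ones \cite{EN}. The Fuchsian case is due to Ghys \cite{Gh}. Leafwise cohomology groups were computed in \cite{ET,MM,MT}. In dimension three, another proof of our rigidity statement could presumably be assembled from these works and Moser's argument. In higher corank one must also exclude deformations that enlarge the leaves (Remark \ref{salem}).

Finally, we return to integration and quantization. Each example has a neighborhood in the space of Poisson structures on which the integration is a single finite dimensional symplectic groupoid, and on which each structure has exactly one star product up to equivalence. All our examples are regular, and we do not prove that $H^2_\pi(M)=0$ implies rigidity in general.

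\section{Rigid Poisson manifolds}

In this section we fix conventions, give the main definitions and dispose of surfaces. Everything is smooth. A \emph{closed} manifold is compact, connected and without boundary, and $\|\cdot\|_s$ is a fixed $C^s$ norm on its tensor fields.

\subsection{The Poisson complex}
Let $\X^q(M)$ be the space of $q$-vector fields. The operator $d=[\pi,\cdot\,]$ makes $\X^\bullet(M)$ a complex, with cohomology $H^\bullet_\pi(M)$. Our signs are such that, for $\pi=\sum A_i\wedge B_i$,
\begin{equation}\label{diff}
du=\sum_i\big(A_i\wedge L_{B_i}u-B_i\wedge L_{A_i}u\big).
\end{equation}
In particular $dY=-L_Y\pi$ for a vector field $Y$. For a $1$-form $\xi$ we put
\[
\cL_\xi=d\,\iota_\xi+\iota_\xi\,d,\qquad \xi^\sharp=\iota_\xi\pi .
\]
The operator $\cL_\xi$ is a derivation of degree zero. It commutes with $d$ and $\iota_\xi$, and acts on functions as the vector field $\xi^\sharp$. The following consequence is immediate.

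\begin{lemma}\label{cartan}
Let $\mathcal C\subset\X^\bullet(M)$ be a graded subspace preserved by $d$ and $\iota_\xi$. If $\cL_\xi$ is bijective on $\mathcal C$, then $h=\iota_\xi\cL_\xi^{-1}$ satisfies $dh+hd=1$ on $\mathcal C$.
\end{lemma}

\subsection{The main definitions}

\begin{definition}
A Poisson structure $\pi$ on a closed manifold is \textbf{rigid} if it has a $C^\infty$ neighborhood in which every Poisson structure is the image of $\pi$ under a diffeomorphism. It is \textbf{infinitesimally rigid} if $H^2_\pi(M)=0$.
\end{definition}

\begin{definition}
A linear map $T$ between spaces of tensor fields is \textbf{tame} if there is an $\ell$ such that $\|Tu\|_s\le C_s\|u\|_{s+\ell}$ for all $s\ge0$. We call $\pi$ \textbf{tamely acyclic} if there are tame maps $h_1\colon\X^2\to\X^1$ and $h_2\colon\X^3\to\X^2$ with
\begin{equation}\label{htpy}
d\,h_1+h_2\,d=1\quad\text{on }\X^2(M).
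\end{equation}
\end{definition}

Differential operators are tame, and so are sums and compositions of tame maps. In dimensions $0$ and $1$ the only bivector is zero, and it is rigid in both senses.

\subsection{Surfaces}

\begin{proposition}\label{surface}
No Poisson structure on a closed surface is rigid or infinitesimally rigid.
\end{proposition}

\begin{proof}
On a surface every bivector is Poisson and is a cocycle. Suppose that $\pi$ has one of the two properties.

Then $\pi$ is transverse to the zero section of $\ext^2TM$. In the rigid case this holds because transverse sections are dense. In the other case it holds because every $L_Y\pi$ vanishes at a point where the $1$-jet of $\pi$ does.

Moreover, $\pi$ is isomorphic to $c\pi$ for some $c>1$. In the rigid case this is clear. In the other case we use the flow of a vector field $Y$ with $L_Y\pi=\pi$.

If $\pi$ has no zeros, this contradicts the invariance of the symplectic area. Otherwise its zero set is a finite union of circles. Along them the modular vector field is tangent, nowhere zero and independent of the chosen density, so its periods are invariants of $\pi$ \cite{Rad}. Passing to $c\pi$ divides the largest period by $c$, which is again a contradiction.
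\end{proof}

\section{The tame case}

The passage from the linear problem to the nonlinear one is the following.

\begin{theorem}\label{NM}
Let $\pi$ be a tamely acyclic Poisson structure on a closed manifold. There are $L\in\mathbb N$ and $\delta>0$ such that every Poisson structure $\pi'$ with $\|\pi'-\pi\|_L<\delta$ is carried to $\pi$ by a diffeomorphism isotopic to the identity.
\end{theorem}

We use three standard facts, for which see \cite{Ham} and \cite[Section 3]{Mar}. The constants depend only on the orders of the norms.
\begin{enumerate}
\item[(i)] For $0\le s\le s'$ with $s'>0$ one has $\|u\|_s\le C\|u\|_0^{1-s/s'}\|u\|_{s'}^{s/s'}$.
\item[(ii)] There are linear operators $S_t$ on vector fields, $t\ge1$, such that for $s\le s'$
\[
\|S_tY\|_{s'}\le Ct^{s'-s}\|Y\|_s,\qquad \|Y-S_tY\|_s\le Ct^{s-s'}\|Y\|_{s'} .
\]
\item[(iii)] There is $\theta>0$ such that, if $\|Y\|_1\le\theta$, the flow $\phi_\tau$ of $Y$ satisfies
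\[
\|\phi_\tau^*u\|_s\le C\big(\|u\|_s+\|Y\|_{s+1}\|u\|_0\big),\qquad 0\le\tau\le1 .
\]
\end{enumerate}
Let $\ell$ be a common loss of derivatives for $h_1$ and $h_2$, and put $a=\ell+2$. We first study one step of the iteration.

\begin{lemma}\label{step}
Let $\pi+z$ be Poisson, let $t\geq1$, and put $Y=S_th_1z$. Define $z'$ by $\phi_1^*(\pi+z)=\pi+z'$, where $\phi_\tau$ is the flow of $Y$. If $\|z\|_a$ is less than a fixed constant, then
\begin{align}
\|z'\|_0&\le C\big(\|z\|_a^2+t^{-8a}\|z\|_{9a}\big),\label{low}\\
\|z'\|_s&\le C_s\,t^a\|z\|_s\qquad(s\ge a).\label{high}
\end{align}
\end{lemma}

\begin{proof}
We have $\|Y\|_2\le C\|z\|_a$, so (iii) applies. Since $L_Y\pi=-dY$, Taylor's formula gives
\[
z'=z-dY+\int_0^1\phi_\tau^*\big(L_Yz-(1-\tau)L_Y\,dY\big)\,d\tau .
\]
The $C^0$ norm of the integral is at most $C\|z\|_a^2$. The Jacobi identity for $\pi+z$ reads $dz=-\frac12[z,z]$. Hence, by \eqref{htpy},
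\[
z-dY=-\tfrac12h_2[z,z]+d(1-S_t)h_1z .
\]
The first term has $C^0$ norm at most $C\|z\|_{\ell+1}^2$. By (ii), the second has $C^0$ norm at most
\[
Ct^{1-(9a-\ell)}\|h_1z\|_{9a-\ell}\le Ct^{-8a}\|z\|_{9a}.
\]
This proves \eqref{low}.

For \eqref{high} we write $z'=\phi_1^*z-\int_0^1\phi_\tau^*\,dY\,d\tau$. As $\|z\|_0$ and $\|Y\|_1$ are bounded, (iii) gives $\|z'\|_s\le C_s(\|z\|_s+\|Y\|_{s+1})$. Finally,
\[
\|Y\|_{s+1}\le C_st^{\ell+1}\|h_1z\|_{s-\ell}\le C_st^a\|z\|_s .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{NM}]
Take $t_0$ large and set $t_{j+1}=t_j^{3/2}$, $L=9a$ and $\delta=t_0^{-3a}$. Start from $z_0=\pi'-\pi$. Let $Y_j$ and $z_{j+1}$ be obtained from $z_j$ by Lemma \ref{step} with $t=t_j$. We claim that
\begin{equation}\label{ind}
\|z_j\|_0\le t_j^{-3a},\qquad \|z_j\|_{9a}\le t_j^{3a}.
\end{equation}
This is true for $j=0$. If it is true for $j$, then $\|z_j\|_a\le Ct_j^{-7a/3}$ by (i). So the lemma applies and gives
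\[
\|z_{j+1}\|_0\le C\big(t_j^{-14a/3}+t_j^{-5a}\big),\qquad \|z_{j+1}\|_{9a}\le Ct_j^{4a}.
\]
Since $t_{j+1}^{3a}=t_j^{9a/2}$ and $4<9/2<14/3$, we obtain \eqref{ind} for $j+1$, provided that $t_0$ is large in terms of $C$.

Now fix $s\ge a$, and let constants depend on $s$ and $\pi'$. We have $t_0\cdots t_{j-1}\le t_j^2$, and $t_j$ grows faster than any exponential. Thus \eqref{high} gives $\|z_j\|_{3s}\le Ct_j^{3a}$. By (i) and \eqref{ind},
\[
\|z_j\|_s\le C\|z_j\|_0^{2/3}\|z_j\|_{3s}^{1/3}\le Ct_j^{-a}.
\]
It follows that $z_j\to0$ in $C^\infty$ and that $\sum_j\|Y_j\|_s<\infty$ for every $s$.

Let $\Psi_\tau$ be the flow of the time dependent vector field equal to $-Y_j$ for $\tau\in[j,j+1)$. Then $(\Psi_j)_*\pi'=\pi+z_j$. All $C^s$ norms of this vector field are integrable over $[0,\infty)$. By Gronwall's inequality, $\Psi_\tau$ converges in $C^\infty$ to a map $\Psi$ with everywhere invertible differential. The diffeomorphisms $\Psi_\tau$ converge to it in $C^1$, so $\Psi$ is a diffeomorphism isotopic to the identity. In the limit, $\Psi_*\pi'=\pi$.
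\end{proof}

\section{Examples of homogeneous Poisson manifolds}

Our manifolds are quotients $M=\Gamma\backslash G$ of a Lie group by a discrete cocompact subgroup. We regard the elements of $\g$ as left invariant vector fields on $M$, so that
\[
\X^\bullet(M)=C^\infty(M)\otimes\ext^\bullet\g .
\]
The bivector will belong to $\ext^2\g$. In that case \eqref{diff} shows that $d$ is built from left invariant vector fields acting on the first factor and linear maps of the second.

\subsection{Mapping tori of Pisot units}\label{pisot}
A \emph{Pisot unit} is a real algebraic unit $\beta>1$ whose other conjugates have modulus less than $1$. There is one in each degree $k\ge2$, namely the positive root of $x^k-x^{k-1}-\dots-x-1$ \cite{Bra}. The square of a Pisot unit is a Pisot unit that generates the same field. We may therefore assume that all real conjugates of $\beta$ are positive.

Put $K=\mathbb Q(\beta)$ and $\mathcal O=\Z[\beta]$. The given real embedding of $K$ splits the algebra $K_\R=K\otimes\R$ as $\R\times W$, where $W$ is a product of copies of $\R$ and $\mathbb C$. Let $\varepsilon=(1,0)\in\R\times W$. We can write $\beta=e^b$ in $K_\R$, where $b=(\log\beta,b')$ and all components of $b'$ have negative real part.

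For $r\ge1$ let $N=K_\R^{r-1}\times K_\R^{r-1}\times K_\R$, with product
\[
(x,y,z)(x',y',z')=\Big(x+x',\;y+y',\;z+z'+\sum_ix_iy_i'\Big).
\]
We call the $2r-1$ factors $K_\R$ the \emph{slots} of $N$. The points with entries in $\mathcal O$ form a cocompact lattice $\Lambda$. The maps
\[
\alpha_t(x,y,z)=(e^{tb}x,\,e^{tb}y,\,e^{2tb}z)
\]
are automorphisms of $N$, and $\alpha_1(\Lambda)=\Lambda$ because $\beta$ is a unit. We set
\[
G=N\rtimes_\alpha\R,\qquad \Gamma=\Lambda\rtimes\Z,\qquad M_{\beta,r}=\Gamma\backslash G .
\]
This is a closed manifold of dimension $1+k(2r-1)$, fibered over the circle by the coordinate $t$.

Let $H=(2\log\beta)^{-1}\partial_t$. Let $X_i,Y_i,E\in\g$ be given by $\varepsilon$ in the slots $x_i,y_i,z$ respectively. They span with $H$ a subalgebra $\mathfrak f$, whose nonzero brackets are
\[
[H,X_i]=\tfrac12X_i,\qquad [H,Y_i]=\tfrac12Y_i,\qquad [H,E]=E,\qquad [X_i,Y_i]=E .
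\]
We have $\g=\mathfrak f\oplus\mathfrak w$, where $\mathfrak w$ consists of the elements of the Lie algebra of $N$ with entries in $W$. The subspace $\mathfrak w$ commutes with $X_i,Y_i,E$. On it, $\operatorname{ad}H$ is semisimple and its eigenvalues have negative real part. We define
\[
\pi=H\wedge E+\sum_{i=1}^{r-1}X_i\wedge Y_i .
\]
A direct computation gives, for $w\in\mathfrak w$,
\begin{equation}\label{lie}
\begin{gathered}
L_H\pi=\pi,\qquad L_E\pi=0,\qquad L_w\pi=-[H,w]\wedge E,\\
L_{X_i}\pi=\tfrac12X_i\wedge E,\qquad L_{Y_i}\pi=\tfrac12Y_i\wedge E .
\end{gathered}
\end{equation}
Inserting this in \eqref{diff} we find
\[
[\pi,\pi]=-E\wedge\sum_iX_i\wedge Y_i+\sum_iX_i\wedge Y_i\wedge E=0 .
\]
So $\pi$ is a Poisson structure of constant rank $2r$. For $r=1$ the manifold is a torus bundle of dimension $k+1$, and $\pi=H\wedge E$.

\subsection{Triangle groups}\label{triangle}
Let $\Delta\subset PSL_2(\R)$ be a cocompact triangle group, so that the quotient of the hyperbolic plane by $\Delta$ is a sphere with three cone points. Put $M_\Delta=\Delta\backslash PSL_2(\R)$. In terms of a basis with
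\[
[H,E]=2E,\qquad [H,F]=-2F,\qquad [E,F]=H,
\]
we define $\pi=H\wedge E$. This is Poisson because $H$ and $E$ span a subalgebra, which we again denote by $\mathfrak f$. For cone orders $(2,3,7)$ the manifold is the Brieskorn homology sphere $\Sigma(2,3,7)$ \cite{Mil}.

\begin{remark}
In both families the flow of $H$ is Anosov, and the symplectic leaves are its weak stable leaves. The modular vector field of the Haar volume is a nonzero multiple of $E$.
\end{remark}

\section{Existence of rigid Poisson manifolds}

We now come to the main result.

\begin{theorem}\label{main}
Let $(M,\pi)$ be one of the Poisson manifolds $M_{\beta,r}$ or $M_\Delta$.
\begin{enumerate}
\item $H^0_\pi(M)=\R$, $\;H^1_\pi(M)=\R\,[E]$, and $H^q_\pi(M)=0$ for all $q\ge2$.
\item There are $L\in\mathbb N$ and $\delta>0$ such that every Poisson structure $\pi'$ with $\|\pi'-\pi\|_L<\delta$ is carried to $\pi$ by a diffeomorphism isotopic to the identity.
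\end{enumerate}
Consequently, a closed rigid Poisson manifold of dimension $n$ exists if and only if $n\neq2$. The same holds for infinitesimal rigidity. In both cases every positive even rank occurs.
\end{theorem}

The last assertions follow from (1), (2) and Proposition \ref{surface}. Indeed, the manifolds $M_{\beta,1}$ have all dimensions $n\ge3$, and $M_{\beta,r}$ has rank $2r$.

For (1) and (2) we shall split $\X^\bullet(M)$, by tame projections, into finitely many subcomplexes. One of them is spanned by the constants $1$ and $E$ and has zero differential. On each of the others we construct a tame $h$ with $dh+hd=1$. This gives (1) and shows that $\pi$ is tamely acyclic, so that (2) follows from Theorem \ref{NM}. Sections \ref{A}--\ref{C} carry this out for $M_{\beta,r}$, and Section \ref{D} for $M_\Delta$.

\subsection{Decomposition along the fibers}\label{A}
Number the slots of $N$ from $1$ to $2r-1$, beginning with $z$. Let $V_j$ be the one among $E,X_i,Y_i$ that belongs to the $j$-th slot. Let $N_j\subset N$ consist of the elements supported in the first $j$ slots, with $N_0$ trivial. Each $N_j$ is normal in $G$, and $N_j/N_{j-1}\cong K_\R$ is central in $N/N_{j-1}$.

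Let $\mathcal F_j$ be the space of smooth functions on $G$ that are invariant under left multiplication by $\Gamma$ and by $N_j$. Thus $\mathcal F_0=C^\infty(M)$ and $\mathcal F_{2r-1}=C^\infty(\R/\Z)$.

Left multiplication by $N_j/N_{j-1}$ induces an action of the torus $T=K_\R/\mathcal O$ on $\Lambda N_{j-1}\backslash G$. The generator of $\Z\subset\Gamma$ normalizes this action. Hence averaging over $T$ defines a projection $\mathcal F_{j-1}\to\mathcal F_j$, whose kernel we denote by $\mathcal K_j$. This projection loses no derivatives and commutes with all left invariant vector fields. We obtain a decomposition
\begin{equation}\label{decomp}
\X^\bullet(M)=\bigoplus_{j=1}^{2r-1}\big(\mathcal K_j\otimes\ext^\bullet\g\big)\;\oplus\;\big(C^\infty(\R/\Z)\otimes\ext^\bullet\g\big)
\end{equation}
that is preserved by $d$ and by $\iota_\xi$ for every $\xi\in\g^*$.

For such a $\xi$ the derivation $\cL_\xi$ preserves $\ext^\bullet\g$. Therefore
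\begin{equation}\label{m}
\cL_\xi=\xi^\sharp\otimes1+1\otimes m_\xi ,
\end{equation}
where $m_\xi$ is the derivation of $\ext^\bullet\g$ with $m_\xi u=-\iota_\xi L_u\pi$ for $u\in\g$. The two terms in \eqref{m} commute.

\subsection{The oscillating part}\label{B}

\begin{lemma}\label{dioph}
The operator $V_j\colon\mathcal K_j\to\mathcal K_j$ is bijective, with tame inverse.
\end{lemma}

\begin{proof}
The characters of $T$ are $v\mapsto\exp(2\pi i\operatorname{Tr}(av))$, where $a$ runs through the dual lattice $\mathcal O^\vee\subset K$. Write $|a|$ for the absolute value of $a$ in the given real embedding, and $\|a\|$ for the largest modulus of its conjugates. A fixed integer multiple of $\mathcal O^\vee$ consists of algebraic integers. So the field norm of a nonzero $a\in\mathcal O^\vee$ is bounded away from zero, and
\begin{equation}\label{liouville}
|a|\ge c\,\|a\|^{1-k}.
\end{equation}

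At a point $g\in G$ with coordinate $t$ we have $\operatorname{Ad}_gV_j\equiv\beta^{et}V_j$ modulo the Lie algebra of $N_{j-1}$. Here $e=2$ for $j=1$ and $e=1$ otherwise. Thus, on $\Lambda N_{j-1}\backslash G$, the vector field $V_j$ is $\beta^{et}$ times the generator of the $T$-action in the direction $\varepsilon$.

Expand $f\in\mathcal K_j$ as $f=\sum_{a\ne0}f_a$ according to the characters of $T$. Since $\operatorname{Tr}(a\varepsilon)$ is the real number $a$, we have $V_jf_a=2\pi i\,a\,\beta^{et}f_a$. The only possible solution of $V_ju=f$ with zero average is therefore
\[
u=\beta^{-et}\sum_{a\ne0}\frac{f_a}{2\pi i\,a}.
\]
On any compact range of $t$, integration by parts on $T$ gives $\|f_a\|_s\le C_s\|a\|^{-2k}\|f\|_{s+2k}$. The sum of $\|a\|^{-k-1}$ over the nonzero points of a lattice of rank $k$ is finite. By \eqref{liouville}, the series converges and $\|u\|_s\le C_s\|f\|_{s+2k}$ there.

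By uniqueness, $u$ is real and is invariant under $\Z\subset\Gamma$. Hence $u\in\mathcal K_j$, and the estimate for $0\le t\le1$ is an estimate on $M$.
\end{proof}

\begin{proposition}
The complex $\mathcal K_j\otimes\ext^\bullet\g$ has a tame contraction.
\end{proposition}

\begin{proof}
Let $H^*,E^*,X_i^*,Y_i^*$ be the dual basis of $\mathfrak f^*$, extended by zero on $\mathfrak w$. Then
\[
(H^*)^\sharp=E,\qquad (X_i^*)^\sharp=Y_i,\qquad (-Y_i^*)^\sharp=X_i .
\]
So there is a $\xi$ with $\xi^\sharp=V_j$ that vanishes on $E$ and on $\mathfrak w$. By \eqref{lie}, $m_\xi$ sends $H$ to $-V_j$, sends $X_i$ and $Y_i$ into $\R E$, and kills $E$ and $\mathfrak w$. It is thus nilpotent on $\g$, and hence on $\ext^\bullet\g$.

By \eqref{m} and Lemma \ref{dioph}, $\cL_\xi$ is invertible on $\mathcal K_j\otimes\ext^\bullet\g$. Its inverse is the finite sum
\[
\sum_{p\ge0}V_j^{-p-1}\otimes(-m_\xi)^p ,
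\]
which is tame. Lemma \ref{cartan} now applies.
\end{proof}

\subsection{The averaged part}\label{C}

\begin{proposition}
The complex $C^\infty(\R/\Z)\otimes\ext^\bullet\g$ is the direct sum of the span of $1$ and $E$ and of a subcomplex with a tame contraction. The two projections are tame.
\end{proposition}

\begin{proof}
This time take $\xi=E^*$, so that $\xi^\sharp=-H$. By \eqref{lie},
\[
m_\xi E=0,\quad m_\xi H=H,\quad m_\xi X_i=\tfrac12X_i,\quad m_\xi Y_i=\tfrac12Y_i,\quad m_\xi w=-[H,w].
\]
Thus $m_\xi$ is semisimple on $\g$, its kernel is $\R E$, and all its other eigenvalues have positive real part. This is where the Pisot condition is used. Since $E\wedge E=0$, the kernel of $m_\xi$ on $\ext^\bullet\g$ is spanned by $1$ and $E$, and all other eigenvalues on $\ext^\bullet\g$ again have positive real part.

If $u$ is a complex eigenvector with eigenvalue $\mu$, then
\[
\cL_\xi\big(e^{2\pi ipt}u\big)=\Big(\mu-\frac{\pi i\,p}{\log\beta}\Big)e^{2\pi ipt}u,\qquad p\in\Z .
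\]
The factor vanishes only for $\mu=0$ and $p=0$, and otherwise it is bounded away from zero. So the complex is the direct sum of the kernel of $\cL_\xi$, which is spanned by $1$ and $E$, and of its image. The projections and the inverse of $\cL_\xi$ on the image are bounded Fourier multipliers, hence tame. The image is preserved by $d$ and $\iota_\xi$, and Lemma \ref{cartan} applies to it.
\end{proof}

As $d1=dE=0$, the decomposition \eqref{decomp} and the last two propositions prove Theorem \ref{main} for $M_{\beta,r}$. This already gives all its assertions on dimensions and ranks.

\begin{remark}\label{salem}
The condition on the conjugates cannot simply be dropped. Let $r=1$, and suppose that $\beta$ has a pair of nonreal conjugates on the unit circle, as a Salem number does. The area bivector $\sigma$ of the corresponding factor $\mathbb C\subset W$ commutes with $H$ and $E$. Then $\pi+\tau\sigma$ is Poisson, and it has rank $4$ for every $\tau\neq0$. This deformation is not a deformation of the symplectic foliation.
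\end{remark}

\subsection{The case of triangle groups}\label{D}
On $M_\Delta$, formula \eqref{diff} shows that $\X^\bullet(M)=\mathcal C_0\oplus\mathcal C_2$ as a complex. The terms of the two summands are
\begin{align*}
\mathcal C_0&:\qquad v,\qquad\;\; aH+bE,\qquad\qquad\qquad wH\wedge E,\\
\mathcal C_2&:\qquad vF,\qquad aH\wedge F+bE\wedge F,\qquad wH\wedge E\wedge F,
\end{align*}
where $v,a,b,w$ are functions. On these coefficients the differential of $\mathcal C_m$ is
\[
dv=\big(Ev,\,-(H-m)v\big),\qquad d(a,b)=(H-m-2)a+Eb .
\]
Consider the Casimir operator $\Omega=H^2+2H+4FE=H^2-2H+4EF$, acting on the coefficients. The next lemma is an explicit instance of the principle of Casselman and Osborne \cite{CO}.

\begin{lemma}\label{casimir}
Define $s$ on $\mathcal C_m$ by
\[
sv=0,\qquad s(a,b)=4Fa-(H+m+2)b,\qquad sw=\big((H+m)w,\,4Fw\big).
\]
Then $ds+sd=\Omega-m(m+2)$.
\end{lemma}

\begin{proof}
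On the first term the left hand side is $4FE+(H+m+2)(H-m)$. On the last term it is $4EF+(H-m-2)(H+m)$. Both are equal to $\Omega-m(m+2)$.

On the middle term these two expressions are the diagonal entries of a $2\times2$ matrix. Its other entries are
\[
(H+m)E-E(H+m+2)\qquad\text{and}\qquad 4F(H-m-2)-4(H-m)F,
\]
and they vanish by the commutation relations.
\end{proof}

We recall the decomposition of $L^2(M_\Delta)$ into irreducible representations \cite[Chapter 2]{Bump}. It consists of:
\begin{enumerate}
\item the constants;
\item one spherical representation for each eigenvalue $\lambda>0$, counted with multiplicity, of the Laplacian of the quotient orbifold, on which $\Omega=-4\lambda$;
\item the two discrete series of weight $2j$, $j\ge1$, on which $\Omega=4j(j-1)$. Each has multiplicity equal to the dimension of the space of holomorphic automorphic forms of weight $2j$.
\end{enumerate}
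For an orbifold of genus $g$ with $\nu$ cone points, this dimension is $g$ in weight $2$ and $3g-3+\nu$ in weight $4$. For a triangle group both numbers are zero. Since the Laplacian has discrete spectrum, $\Omega$ and $\Omega-8$ have bounded inverses on the functions of mean zero in $L^2$.

These inverses commute with the group action. They are therefore bounded on all Sobolev spaces, and so they are tame by the Sobolev embedding theorem. By Lemma \ref{casimir}, the operator $s\,(\Omega-m(m+2))^{-1}$ is a tame contraction of the part of $\mathcal C_m$ with coefficients of mean zero. For $m=2$ it also contracts the part with constant coefficients, on which $\Omega-8=-8$.

There remains the constant part of $\mathcal C_0$. It is spanned by $1,E,H,H\wedge E$, with $d1=dE=0$ and $dH=-2H\wedge E$. So it is the sum of the span of $1$ and $E$ and of a contractible complex. This completes the proof of Theorem \ref{main}. \qed

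\section{Integration and quantization}

We finish with the two counterparts of a Poisson manifold mentioned in the Introduction. Let $(M,\pi)$ be as in Theorem \ref{main}, with $n=\dim M$.

\begin{proposition}\label{groupoid}
The Poisson manifold $(M,\pi)$ is integrable. Its source simply connected symplectic groupoid is an action groupoid $G^*\ltimes M$, where $G^*$ is a solvable Lie group diffeomorphic to $\R^n$.
\end{proposition}

\begin{proof}
Since $d$ preserves $\ext^\bullet\g$, the left invariant $1$-forms are closed under the bracket of the cotangent Lie algebroid. They form a Lie algebra $\g^*$, and $T^*M$ is the action algebroid $\g^*\ltimes M$. The anchor maps $\g^*$ onto the solvable algebra $\mathfrak f$. Its kernel consists of conormal forms of a regular Poisson structure, so it is abelian. Hence $\g^*$ is solvable, and its simply connected group $G^*$ is diffeomorphic to $\R^n$.

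As $M$ is compact, the action integrates to $G^*$. The action groupoid is a source simply connected integration of $T^*M$, and it is therefore a symplectic groupoid \cite{CF04}.
\end{proof}

\begin{corollary}
Every Poisson structure $\pi'$ sufficiently close to $\pi$ is integrable, with source simply connected symplectic groupoid isomorphic to $G^*\ltimes M$. The relational symplectic groupoid that \cite{CC} attaches to $\pi'$ is equivalent to this groupoid.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{main} and Proposition \ref{groupoid}. For an integrable Poisson manifold, the path space relational symplectic groupoid is equivalent to the source simply connected integration \cite[Section 9]{CC}. This gives the second.
\end{proof}

\begin{corollary}
Up to equivalence, $(M,\pi)$ has exactly one star product. The same is true of every Poisson structure sufficiently close to $\pi$.
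\end{corollary}

\begin{proof}
By Kontsevich's theorem \cite{Kon}, equivalence classes of star products for $\pi$ correspond to formal Poisson structures $\pi_\hbar=\pi+O(\hbar)$, modulo the group $\exp(\hbar\,\X^1(M)[[\hbar]])$. If $\pi_\hbar=\pi+\hbar^j\pi_j+O(\hbar^{j+1})$, then $d\pi_j=0$. So $\pi_j=dY$ for some $Y$, and $\exp(\hbar^jL_Y)\pi_\hbar=\pi+O(\hbar^{j+1})$. The product of these transformations converges $\hbar$-adically and carries $\pi_\hbar$ to $\pi$. Nearby Poisson structures are isomorphic to $\pi$.
\end{proof}

We do not know a closed rigid Poisson manifold of nonconstant rank. Nor do we know whether the estimates assumed in Theorem \ref{NM} are needed. We expect that they are not.

\begin{conjecture}
Every infinitesimally rigid Poisson structure on a closed manifold is rigid.
\end{conjecture}

\end{document}
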